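\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Sharp constants in the quasi-Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the quasi-Harnack inequality of De Silva and Savin depends on the ellipticity parameter $\La$ in dimension $n\ge3$. The oscillation decreases by $\exp(-C\La^{n-1})$, and the small scale measure hypothesis is needed only with a density larger than $1/2$. Neither the power $n-1$ nor the threshold $1/2$ can be lowered.

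The power is optimal already for solutions of uniformly elliptic equations. We show that the best H\"older exponent $\alpha$ and the best Harnack constant $H$ in the Krylov--Safonov theorem satisfy $\log(1/\alpha)\sim\La^{n-1}$ and $\log H\sim\La^{n-1}\log\La$, up to dimensional factors.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Krylov and Safonov \cite{KS} attaches a H\"older exponent and a Harnack constant to the class of equations
$$a^{ij}(x)u_{ij}=0,\qquad I\le (a^{ij})\le \La I .$$
Both come from a measure estimate for supersolutions. Mooney \cite{M} proved it in the following quantitative form.

{\bf Weak Harnack inequality.} {\it If $u>0$ is a supersolution in $B_4$ and $u(0)=1$, then
$$|\{u>T\}\cap B_{1/2}|\le C\,T^{-c\La^{1-n}},$$
with $c$, $C$ depending only on $n$.}

De Silva and Savin \cite{DS} showed that oscillation decay does not require an equation. It suffices that $u$ obeys comparison with certain quadratic polynomials in balls of a fixed small radius $r$, and that a measure estimate with density $1-\delta(n)$ holds at one scale $C(n,\La)r$. Their theorem applies to difference equations, nonlocal equations and degenerate homogenization. Its proof needs $\delta(n)$ to be small, and it does not follow the dependence on $\La$.

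Here we find the optimal form of that theorem for $n\ge3$. Comparison alone implies Mooney's estimate for the minimum of $u$ over balls of radius $C(n)\La r$. Any density above $1/2$ then makes the oscillation drop by $\exp(-C\La^{n-1})$.

The larger part of the paper shows that this is best possible, even when $u$ solves an equation. Safonov \cite{Sa} proved that the H\"older exponent tends to $0$ as $\La\to\infty$ in dimension three, and \cite{M} bounds it from below by $\exp(-C\La^{n-1})$. Radial solutions give a Harnack constant of only $e^{c\La}$. We prove that Mooney's bound for the exponent is attained, and that the logarithm of the Harnack constant has the larger order $\La^{n-1}\log\La$. This difference between the two constants does not occur in divergence form, where both logarithms have order $\sqrt\La$ by Bombieri and Giusti \cite{BG} and Guerra \cite{G}.

A related problem is the best exponent in the $W^{2,\eps}$ estimate \cite{ASS}. Nascimento and Teixeira \cite{NT} found it for $n=2$, and for $n=3$, $\La\le4$. One of our lemmas shows that its order is $\La^{1-n}$, as conjectured in \cite{M}. That lemma uses laminates, as in \cite{MS}. Chen, Trudinger and Wang \cite{CTW} use similar splittings of diagonal matrices, stopped according to the number of negative entries, for the maximum principle. See also \cite{LST} for a recent counterexample to $W^{1,1}$ estimates. Laminates make a Hessian large on most of a domain. Our task is to make the \emph{value} of one of two supersolutions large at \emph{every} point.

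Section 2 contains the definitions and the statements, and Section 3 the proofs of the two-scale estimates. The pair of supersolutions is built in Section 4. In Section 5 we derive the sharp Krylov--Safonov constants and the optimality of the two-scale results.

\section{Statement of the main results}

Throughout, $n\ge3$ and $\La\ge2$. The constants $c,C,C_0,\dots$ depend only on $n$. The following classes come from \cite{DS}, except that $\delta$ is now a parameter.

\begin{defn}
A function $u\in C(B_1)$ belongs to $\mathcal P^I_\La(r)$ if there is no ball $B_r(x_0)\subset B_1$ in which it is touched from below at $x_0$ by $aP_\La(x-x_0)$, where $a\in I$ and
$$P_\La(x)=\tfrac\La2(x\cdot\xi)^2-\tfrac12|x|^2+b\cdot x+d,\qquad |\xi|=1,\quad |b|,|d|\le1 .$$
\end{defn}

\begin{defn}
A function $0\le u\in C(B_1)$ belongs to $\mathcal W^a_{M,\delta}(\rho)$ if
$$|\{u\le Ma\}\cap B_\rho(x_0)|\ge(1-\delta)|B_\rho|$$
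whenever $u(x_0)\le a$ and $B_{2\rho}(x_0)\subset B_1$.
\end{defn}

Our version of \cite[Theorem 2.3]{DS} is the following.

\begin{thm}\label{main}
Let $0\le\delta<1/2$, $M\ge1$, $a=1/(4M)$ and $\eta=a\exp(-C_0\La^{n-1})$. If $0\le u\le1$ and
$$u,\ 1-u\ \in\ \mathcal P_\La^{[\eta,a]}(r)\cap\mathcal W^a_{M,\delta}(\rho),\qquad \frac{C_0\La r}{1-2\delta}\le\rho\le\frac18,$$
then $\osc_{B_{1/2}}u\le1-\eta$.
\end{thm}

It follows from an estimate which does not involve the class $\mathcal W$.

\begin{thm}\label{WH}
Let $0\le u\in\mathcal P^{[1,T]}_\La(r)$, with $u(\bar x)\le1$ for some $\bar x\in B_{1/2}$. If $\rho:=\bar C\La r\le1/100$, where $\bar C=\bar C(n)$, then
$$\Big|\Big\{x\in B_{1/2}:\ \min_{\overline B_\rho(x)}u>T\Big\}\Big|\le C\,T^{-c\La^{1-n}} .$$
\end{thm}

Let $\mathcal M^\pm_\La$ be the Pucci operators with constants $1,\La$. Let $S(\La)$ be the class of viscosity solutions of $\mathcal M^-_\La(D^2u)\le0\le\mathcal M^+_\La(D^2u)$ in $B_1$, see \cite{CC}. Denote by $\alpha(n,\La)$ the supremum of the $\alpha$ with $S(\La)\subset C^\alpha_{loc}$. Denote by $H(n,\La)$ the least constant such that $\sup_{B_{1/2}}u\le H\inf_{B_{1/2}}u$ for all positive $u\in S(\La)$.

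\begin{thm}\label{sharp}
For $\La\ge C$,
\begin{gather*}
\exp(-C\La^{n-1})\le\alpha(n,\La)\le\exp(-c\La^{n-1}),\\
\exp(c\La^{n-1}\log\La)\le H(n,\La)\le\exp(C\La^{n-1}\log\La).
\end{gather*}
\end{thm}

The lower bound for $\alpha$ is Mooney's, and the upper bound for $H$ follows from his estimate by a standard argument. The two opposite bounds are new. In Section \ref{opt} we show that Theorem \ref{main} fails for $\eta=\exp(-c\La^{n-1})$ and for $\delta>1/2$. We also show that the exponent and the radius in Theorem \ref{WH} have the optimal order.

\section{Proof of Theorems \ref{main} and \ref{WH}}

Let $u$ and $\rho$ be as in Theorem \ref{WH}. For $a\ge1$, let $A_a$ be the set of $z\in B_1$ such that $u(z)\le a$ and, for some $|p|\le a$,
$$u(x)\ge u(z)+p\cdot(x-z)-\tfrac a2|x-z|^2\quad\mbox{in }B_1 .$$
These sets are relatively closed and increase with $a$. We assume that all openings used below lie in $[1,T]$, and arrange this at the end. The first two lemmas sharpen \cite[Lemmas 3.3 and 3.1]{DS}.

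\begin{lem}\label{bar}
Let $x_1\in\overline B_{3/4}$ and $\rho\le R\le1/100$. If $\dist(x_1,A_a)\le R$, then $\dist(x_1,A_{a'})\le R/2$ for $a'=e^{C\La}a$.
\end{lem}

\begin{proof}
Let $P$ be the paraboloid at a point $z\in A_a\cap\overline B_R(x_1)$. Put
$$\phi=aR^2\Phi,\qquad \Phi=e^{\gamma(1-|s|^2)},\qquad s=(x-x_1)/R,\qquad\gamma=24\La .$$
The function $u-P-\phi$ is at most $-aR^2$ at $z$, and larger than that outside $\overline B_R(x_1)$. So it has a minimum at some $x_0\in\overline B_R(x_1)$. Write $\Phi_0\ge1$ and $s_0$ for the values at $x_0$. Both $u(x_0)$ and $|\nabla(P+\phi)(x_0)|$ are at most $a''=6\gamma\Phi_0a$. Since $D^2\phi\ge-2\gamma e^\gamma aI$, we get $x_0\in A_{a'}$.

Suppose $|s_0|\ge1/2$, and let $\xi=s_0/|s_0|$. In $B_r(x_0)$ we have $|s-s_0|\le1/(\bar C\La)$. Hence $\Phi_0/2\le\Phi\le2\Phi_0$ there, and
$$D^2\phi=a\Phi(4\gamma^2s\otimes s-2\gamma I)\ge a\Phi_0\big(\tfrac{\gamma^2}4\xi\otimes\xi-5\gamma I\big).$$
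Thus $D^2(P+\phi)\ge a''(\La\xi\otimes\xi-I)$ in $B_r(x_0)$, which contradicts $u\in\mathcal P$.
\end{proof}

A minimum point of $u+10^4|x-\bar x|^2$ lies in $A_C\cap\overline B_{1/100}(\bar x)$. Applying the lemma along a chain of balls, and then in shrinking balls, we obtain
\begin{equation}\label{dense}
\dist(\cdot,A_a)\le R\ \mbox{ in }\overline B_{3/4}\qquad\mbox{if }\ \rho\le R\le1/100,\quad a\ge R^{-C\La}.
\end{equation}

Fix $0<\mu\le c_0$, with $c_0$ small, and set
$$d=\mu/\La,\qquad m(a)=|\{x\in B_{1/2}:\dist(x,A_a)>\rho\}| .$$
We will prove that
\begin{equation}\label{goal}
m(\mu^{-C\La^{n-1}})\le\mu .
\end{equation}
If $\rho\ge d^2$ this follows from \eqref{dense}, because $\La\log\La\le\La^{n-1}$. So assume $\rho<d^2$, and let $a\ge a_0:=d^{-C_1\La}$ with $C_1$ large.

Such openings localize the contact points:
\begin{equation}\label{loc}
\begin{gathered}
\mbox{if $\tfrac a2(h-|x-y|^2)$ is below $u$ in $\overline B_{7/8}$ and nonnegative}\\
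\mbox{somewhere in $\overline B_{2/3}$, then $h\le d^2$.}
\end{gathered}
\end{equation}
Otherwise the paraboloid is at least $ad^2/4$ on a closed ball of radius $d/2$ centered in $B_{3/4}$, against \eqref{dense}. In particular such a paraboloid is below $u$ in $B_1$, and its contact points lie in $A_a\cap\overline B_d(y)$.

\begin{lem}\label{mono}
Let two paraboloids of opening $-a$, with vertices $y_1,y_2\in B_{2/3}$, touch $u$ from below at $z_1,z_2$. If $8\La r\le|y_1-y_2|\le1/10$, then
$$(z_1-z_2)\cdot(y_1-y_2)\ge|y_1-y_2|^2/(16\La).$$
\end{lem}

\begin{proof}
Normalize $a=1$ and $y_1-y_2=\sigma e_n$, $\sigma>0$. The difference of the paraboloids is $\sigma l$ with $l=x_n-const.$, and $l(z_2)\le0\le l(z_1)$. If $P$ is their average, then $u\ge P+\sigma|l|/2$, with equality at $z_1$.

Let $h=\sigma/(4\La)$ and suppose that $s:=l(z_1)-l(z_2)<h/4$. Put $\tilde P=P+\La l^2-\frac12|x-z_1|^2$. Then
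$$u-\tilde P\ge\tfrac\sigma4|l|+\tfrac12|x-z_1|^2\ \mbox{ in }\{|l|\le h\},\qquad (u-\tilde P)(z_1)\le\sigma s/2 .$$
So the minimum over this slab is attained at a point $x_0$ with $|l(x_0)|<h/2$ and $|x_0-z_1|\le\sigma/4$. Since $r\le h/2$, the slab contains $B_r(x_0)$. Moreover $D^2\tilde P=2(\La e_n\otimes e_n-I)$, and $u(x_0),|\nabla\tilde P(x_0)|\le1$. This contradicts $u\in\mathcal P$.
\end{proof}

Next we adapt the convex envelope argument of \cite{M}. There is no pointwise bound on $D^2u$, so we compute the Jacobian after mollifying a Legendre transform. For suitable $1\le C_2\ll C_3$ and $R=C_3\La\rho$, let
$$E_a=\{\dist(\cdot,A_a)\le C_2\rho\},\qquad G_a=B_{1/2}\cap\{\dist(\cdot,A_a)>R\}.$$

\begin{lem}\label{meas}
$|(E_{2a}\setminus E_a)\cap B_{1/2+4d}|\ge c\La^{1-n}|G_a|$.
\end{lem}

\begin{proof}
Consider the convex function
$$\varphi(y)=\max_{x\in\overline B_{7/8}}\Big(x\cdot y-\frac{|x|^2}2-\frac{u(x)}{2a}\Big).$$
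For $y\in B_{2/3}$, the maximizers are the contact points for the opening $-2a$ and the vertex $y$. They lie in $\p\varphi(y)\cap A_{2a}$. As for any convex function,
\begin{equation}\label{cvx}
\operatorname{diam}\p\varphi(\overline B_s(y))\le Cs^{1-n}\,\Delta\varphi(B_{4s}(y)).
\end{equation}

Let $Y$ be the set of points $y_0=(z_0+y')/2$, where a paraboloid of opening $-a$ and vertex $y'$ touches $u$ from below at $z_0\in A_a\cap\overline B_{5/8}$. Subtracting $\frac a2|x-z_0|^2$ from it, we see that $z_0$ is a maximizer for $y_0$ and that
\begin{equation}\label{quad}
0\le\varphi(y)-\varphi(y_0)-z_0\cdot(y-y_0)\le|y-y_0|^2 .
\end{equation}
Let $\Gamma\ge|x|^2/2$ be the convex envelope of $u/a+|x|^2/2$ in $\overline B_{7/8}$, so that $y'\in\p\Gamma(z_0)$. Let
$$V=\{(x+p)/2:\ x\in G_a,\ p\in\p\Gamma(x)\}.$$
The map $(x+p)/2\mapsto x$ is $2$-Lipschitz on the whole graph of $\p\Gamma$. Hence $V$ has outer measure at least $2^{-n}|G_a|$, and $\dist(V,Y)\ge R/2$. By \eqref{dense} and \eqref{loc}, $V\subset B_{1/2+d}$ and $\dist(\cdot,Y)\le2d$ on $V$.

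By Vitali's lemma there are disjoint balls $B_s(y)$, with $y\in V$ and $s=\dist(y,Y)/2$, of total measure at least $c|G_a|$. For each of them \eqref{quad} gives $\Delta\varphi(B_{2s}(y))\le Cs^n$. By Fubini's theorem and Chebyshev's inequality we find $V'\subset B_{1/2+2d}$ such that $|V'|\ge c|G_a|$ and
$$\dist(y,Y)\ge R/4,\qquad\Delta\varphi(B_{4\rho}(y))\le C\rho^n\qquad\mbox{for }y\in V'.$$
Let $\varphi_\rho$ be the mollification of $\varphi$ by a kernel supported in $B_\rho$ and at least $c\rho^{-n}$ in $B_{\rho/2}$. Fix $y\in V'$ and a maximizer $z$. By \eqref{cvx}, $|\nabla\varphi_\rho(y)-z|\le C_2\rho$, and this fixes $C_2$. If some $z_0\in A_a$ were within $2C_2\rho$ of $z$, Lemma \ref{mono} would give $|y-y_0|\le32C_2\La\rho<R/4$. Therefore
$$\nabla\varphi_\rho(V')\subset(E_{2a}\setminus E_a)\cap B_{1/2+4d}.$$
It remains to show that $\det D^2\varphi_\rho\ge c\La^{1-n}$ on $V'$. Then $\nabla\varphi_\rho$ is injective on $V'$ by convexity, and the area formula applies.

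For a unit vector $e$, Lemma \ref{mono} gives $\varphi_e(\cdot+\rho e/4)-\varphi_e\ge\rho/(64\La)$ a.e.\ in $B_{\rho/4}(y)$. Integrating, we get $\varphi_{ee}(B_{\rho/2}(y))\ge c\rho^n/\La$. So all eigenvalues of $D^2\varphi_\rho(y)$ are at least $c/\La$.

We claim that one of them is at least $c$. If not, $\Delta\varphi(B_{\rho/2}(y))\le\eps\rho^n$ with $\eps$ small. By \eqref{cvx}, $\varphi(y+v)\le\varphi(y)+z\cdot v+C\eps\rho^2$ for $|v|=\rho/8$. For $f=u/(2a)+|x-y|^2/2$ this says
$$f(x)\ge f(z)+\tfrac\rho8|x-z|-C\eps\rho^2 .$$
Hence the minimum of $f-|x-z|^2$ over $\overline B_{\rho/16}(z)$ is attained at some $x_0\in B_{\rho/32}(z)$. So a polynomial with Hessian $2aI$ touches $u$ from below in $B_r(x_0)$. By \eqref{loc}, its value and slope at $x_0$ are at most $4ad\le a/\La$. Then some $(a/\La)P_\La$ also touches $u$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{WH}]
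Sum Lemma \ref{meas} over the openings $a,2a,\dots,2^{k-1}a$. The sets on the left are disjoint and miss $E_a$, so
$$ck\La^{1-n}|G_{2^ka}|\le m(a)+C\mu .$$
Take $k\sim C\La^{n-1}$. Using Lemma \ref{bar} $C\log\La$ times we get $m(\La^{C\La}2^ka)\le|G_{2^ka}|$. Thus
$$m(e^{C\La^{n-1}}a)\le(m(a)+\mu)/4\qquad\mbox{for }a\ge a_0.$$
After $C\log(1/\mu)$ iterations we obtain \eqref{goal}, and we have used only openings in $[1,\mu^{-C\La^{n-1}}]$. Choose $\mu$ so that this interval is $[1,T]$. If that gives $\mu>c_0$, the theorem is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the conclusion fails, Theorem \ref{WH} applies to both $u/\eta$ and $(1-u)/\eta$, with $T=a/\eta$. For $C_0$ large the two exceptional sets do not cover $B_{1/2}$. So there are points $x_0,x_1$ within $\bar C\La r$ of some $x\in B_{1/2}$, with $u(x_0)\le a$ and $1-u(x_1)\le a$. The sets $\{u\le1/4\}\cap B_\rho(x_0)$ and $\{u\ge3/4\}\cap B_\rho(x_1)$ are disjoint. Hence $2(1-\delta)\le(1+\bar C\La r/\rho)^n$, which is false for $C_0$ large.
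\end{proof}

\section{A pair of supersolutions}

\subsection{Notation}
In this section $\beta=\beta(n)$ is small, $\La$ is large, and
$$N=\exp(\log^2\La),\qquad\kappa=\La^{-2n}.$$
For a symmetric matrix $H$ with a negative eigenvalue, let
$$t(H)=-\lambda_{min}(H),\qquad K(H)=\max\{1,\tr H/t(H)\}.$$
Then $|H|\le(K+n)t$ and $\mathcal M^-_{K+1}(H)\le0$. If $H$ decreases, then $t$ does not decrease and $K$ does not increase. Also, if $A\ge aI$ with $a>0$, and $A:H\le-\sigma<0$, then
\begin{equation}\label{AK}
t(H)\ge\sigma/\tr A,\qquad K(H)\le\max\{1,\tr(A/a-I)\}.
\end{equation}
We write $t_w=t(D^2w)$ and $K_w=K(D^2w)$, and $t_i,K_i$ when $w=w_i$. Every function to which a lemma below is applied is assumed to satisfy $K_w\le4\La$.

A set or function in $\R^n\setminus\{0\}$ is \emph{invariant} if it is unchanged under $x\mapsto2x$. Estimates are stated in the shell $\Omega=\{1\le|x|_\infty\le2\}$. We call $w=\psi-\log|x|$ \emph{$\ell$-regular}, $\ell\le1/4$, if $\psi$ is invariant and
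$$|D^2w(y)-D^2w(x)|\le t_w(x)\Big(\frac{|x-y|}\ell\Big)^{1/2},\qquad\ell\,(1+|\psi(x)|)\le t_w(x)$$
for $x\in\Omega$ and $|y-x|\le\ell$. A \emph{refinement} of such a $w$ is an $N^{-C}\ell$-regular function $w'$ with $t_{w'}\ge N^{-C}t_w$.

\begin{prop}\label{pair}
There are $\ell$-regular functions $w_0,w_1$, with $K_i\le4\La$ and $\ell\ge e^{-L_1/100}$, such that at each point of $\Omega$
$$t_0\ge e^{L_0}\quad\mbox{or}\quad t_1\ge e^{L_1}.$$
Here we can arrange either of the following:

(i) $L_0=L_1\ge c\La^{n-1}$;

(ii) $L_0\ge c\La^{n-1}\log\La$ and $L_0\ge L_1\ge\La$.
\end{prop}

The plan is to multiply one of the $t_i$ by $e^\tau\gg N^C$, outside a set $F$ of density $C\tau\La^{1-n}$. At the same time we lower $K$ for the other function on $F$, and pay a factor $1+C\tau\La^{1-n}$ elsewhere. On $F$ the two functions exchange roles repeatedly, until both $K_i$ are small. There a cruder construction gives a gain at every remaining point.

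On balls of radius $C\ell/N$, the quantities $D^2w$, $t_w$, $K_w$ are constant up to a relative error $CN^{-1/2}$. Freeze $(1+\kappa/2)K_w\,e\otimes e$ on such balls, with $e$ a lowest unit eigenvector, and use an invariant partition of unity. This gives an invariant matrix field $P=P_w\ge0$, with Lipschitz constant $N^C/\ell$, such that
\begin{equation}\label{P}
(I+P):D^2w\le-\kappa t_w/4,\qquad P:D^2w\le-t_w/2,\qquad\tr P\le(1+\kappa)K_w .
\end{equation}

\subsection{Correctors}
The constants in the interior Schauder estimates \cite{GT} are polynomial in the ellipticity and in the Lipschitz norm of the coefficients. This follows by a linear change of variables in small balls. Below they are therefore at most $N^C$, after scaling.

\begin{lem}\label{hom}
Let $w$ be $\ell$-regular, $N^{-C}\le\delta\le1$, and let $A_\eps$ be invariant matrix fields with $\La^{-1}I\le A_\eps\le\La^2I$. Assume the following for each $x_0\in\Omega$.

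(1) In $B_{N^{-C}\ell}(x_0)$ we have $A_\eps(x)=A(x,x/\eps)$. Here $A(x,y)$ is periodic in $y$, with Lipschitz constants $N^C/\ell$ in $x$ and $N^C$ in $y$.

(2) There is a periodic $\chi$ with $\|\chi\|_{C^2}\le N^Ct_w(x_0)$ and
$$A(x_0,y):(D^2w(x_0)+D^2\chi(y))\le-6\delta\,t_w(x_0).$$
If $\eps\sim N^{-C'}\ell$ with $C'$ large enough, then $w$ has a refinement $w'$ with
$$A_\eps:D^2w'\le-\delta t_w,\qquad|D^2w'|\le N^Ct_w.$$
\end{lem}

\begin{proof}
Let $\chi_\eps=\eps^2\chi(x/\eps)$. Choosing first $R=N^{-C''}\ell$ and then $C'$, we have
$$A_\eps:D^2(w+\chi_\eps)\le-4\delta t_w,\qquad|\chi_\eps|\le\delta R^2t_w(x_0)/N\qquad\mbox{in }B_R(x_0).$$
Let $\mathcal L=A_\eps:D^2-\mu|x|^{-2}$ with $\mu=\La^3R^{-2}$. Then $|x|^2\mathcal L$ is an elliptic operator on the compact manifold $(\R^n\setminus\{0\})/2^\Z$, with negative zero order term. So there is an invariant solution of
$$\mathcal L\phi=-A_\eps:D^2w-2\delta t_w .$$
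Comparison with $(1+3|x-x_0|^2/R^2)/4$ shows that $v(x_0)\le\frac14\sup v^+$ whenever $\mathcal Lv\ge0$ in $B_R(x_0)$.

Suppose the invariant function $\phi/(|x|^2t_w)$ has a positive maximum, attained at $x_0\in\Omega$. In $B_R(x_0)$ we have $\phi\le2\phi(x_0)$ and $\mathcal L(\phi-\chi_\eps)\ge0$. Hence $\phi(x_0)\le3\sup|\chi_\eps|$. It follows that $\mu|x|^{-2}\phi\le\delta t_w$ everywhere, which is the first inequality for $w'=w+\phi$.

The same argument for $-\phi$, with the constant $\La^4t_w(x_0)/\mu$ in place of $\chi_\eps$, gives $|\phi|\le\La^2R^2t_w$. By Schauder estimates, $|D^2\phi|+R^{1/2}[D^2\phi]_{1/2}\le N^Ct_w$ in balls of radius $R$. Together with \eqref{AK}, this shows that $w'$ is a refinement.
\end{proof}

The next lemma is a nondivergence form of the harmonic mean bound of homogenization theory, see \cite{JKO}. We write $\langle\cdot\rangle$ for the mean over a period.

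\begin{lem}\label{harm}
Let $A_1>0$, $P\ge0$ and $H$ be constant matrices with $P:H\le0$. Let $f>0$ be periodic and Lipschitz, and let $\langle1/f\rangle\le1/\bar f$. Then there is a periodic $\chi$ such that $(A_1+fP):(H+D^2\chi)$ is a constant not larger than $(A_1+\bar fP):H$, and
$$\langle(A_1:D^2\chi)^2\rangle^{1/2}\le|P:H|\max f .$$
\end{lem}

\begin{proof}
Let $T\ge0$ be the Fourier multiplier with symbol $Pk\cdot k/A_1k\cdot k$, equal to $0$ on constants. The operator $1/f+T$ is positive and self-adjoint in $L^2$. Put $v=(1/f+T)^{-1}1$. Then $\langle v^2\rangle^{1/2}\le\max f$. By the Cauchy--Schwarz inequality, $\langle v\rangle\langle1/f\rangle\ge1$.

Let $b=-P:H$ and solve $A_1:D^2\chi=b(v-\langle v\rangle)$. Then $P:D^2\chi=bTv=b(1-v/f)$, and so
$$(A_1+fP):(H+D^2\chi)=A_1:H-b\langle v\rangle\le A_1:H-b\bar f.$$
By elliptic regularity $\chi\in C^{2,1/2}$.
\end{proof}

\subsection{A gain outside a small set}
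For numbers $K,\tau\ge1$ and $K'$ with $C\max\{K,\tau^2\}\le K'\le\La$, set
\begin{equation}\label{theta}
\theta=(K/K')^{n-1}+\tau\,(K')^{1-n}.
\end{equation}

\begin{lem}\label{lam}
Let $t(H)=1$ and $K(H)\le K$. There is $\phi\in C_c^\infty((0,1)^n)$ such that $H'=H+D^2\phi$ satisfies
$$t(H')\ge1/4,\qquad K(H')\le K',\qquad|\phi|+|D^3\phi|\le N^Ct(H').$$
Moreover $H'\le-e^\tau I$ on disjoint cubes in $(0,1)^n$ with sides at least $N^{-C}$ and total measure at least $1-C\theta$.
\end{lem}

\begin{proof}
Let $m=cK'$. We add compactly supported perturbations in nested cubes, and $H'$ denotes the current Hessian. Whenever a cube is subdivided, the new cubes may be rotated, have relative size at least $\La^{-C}$, and fill all but a fraction $C\kappa$ of it. The leftover is not modified again.

\emph{Splitting.} Suppose $H'\le D$ in a cube, where $D$ is diagonal in the axes of the cube, with entries in $[-8s,8ms]$. Write $d_i=(1-p)d_-+pd_+$ with $d_\pm$ in the same interval. Assume that some other entry is at most $-s$.

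Take the periodic step function of $x_i$ with values $d_\pm-d_i$ and mean zero. Mollify it and integrate it twice. Then give it relative period $\La^{-C}$ and cut it off near the boundary of the cube. For the resulting function $\phi_1$, the matrix $D+D^2\phi_1$ stays within $s/2$ of the segment obtained by letting $d_i$ vary in $[d_-,d_+]$. On the new cubes it equals $D$ with $d_i$ replaced by $d_-$ or $d_+$, and the latter occurs on a fraction at most $p$. After adding $\phi_1$, we have $t(H')\ge s/2$ and $K(H')\le Cm\le K'$ in the whole cube.

\emph{Types.} A cube has \emph{type $j$ and size $s$} if $H'\le s\diag(m,\dots,m,-1,\dots,-1)$ in it, with $j$ entries $m$, up to a permutation of its axes. Its weight is its measure times $Z_j$, where
$$Z_j=(C_4/m)^{n-1-j}\quad(1\le j\le n-1),\qquad Z_0=C_5\tau Z_1/m .$$
Since $K'\ge C\tau^2$, we may assume $Z_{j-1}\le Z_j/8$. Cubes of type $n-1$ are discarded.

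Initially $H\le\diag(K+n,\dots,K+n,-1)$ in an eigenbasis. We split each positive entry into $-1$ and $m$. Type $j$ then occupies a fraction at most $(CK/m)^j$, so the total weight is at most $C\theta$. We now apply the following moves repeatedly.

\emph{Type $1\le j\le n-2$.} Split the entries $-s$, one at a time, into $-8s$ and $8ms$. Here $p\le1/m$. As soon as a cube has only one negative entry, discard it with weight factor $Z_{n-1}=1$. In the other cubes, split the entries $ms$ into $-8s$ and $8ms$. Here $p\le1/4$. The new size is $8s$, and the mean weight factor is at most
$$\sum_{i=1}^{n-1-j}\binom ni m^{-i}Z_{j+i}+\frac14Z_j+Z_{j-1}\le\frac12Z_j,$$
if $C_4$ is large.

\emph{Type $0$.} Rescale the inscribed ball to $B_1$. Choose a smooth nonincreasing $h$, equal to $2e^\tau$ on $[0,1-C\tau/m]$ and to $1$ near $1$, with $|h'|\le mh/8$ and $|h''|\le Cm^2h$. Add the radial function $\phi_1\in C_c^\infty(B_1)$ with $\nabla\phi_1=-s(h(|x|)-1)x$. With $\nu=x/|x|$,
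$$-sI+D^2\phi_1=-s\,(hI+|x|h'\,\nu\otimes\nu),\qquad|\phi_1|+|D^3\phi_1|\le Cm^2sh .$$
In the inner ball $H'\le-e^\tau I$. The cubes there are \emph{finished} and get weight $0$. Outside $B_1$ we have cubes of type $0$. In the shell between, small cubes with an edge along $\nu$ have type $1$ and size $sh/2$, with $h$ frozen. If $C_5$ is large, the mean weight factor is at most
$$(1-c)Z_0+C\tau Z_1/m\le(1-c/2)Z_0 .$$

The total weight never increases, so the discarded cubes have measure at most $C\theta$. The weight of the active cubes decays geometrically. After $C\log\La$ moves their measure is at most $\kappa$, and we stop. The leftovers have measure at most $C\kappa\log\La\le\theta$, and all sides are at least $N^{-C}$.

Along a nested chain of cubes, the size never falls below half of an earlier value. Each perturbation and its third derivatives are bounded by $N^Cs$, or by $N^Csh$ in the radial case. The pointwise bounds follow.
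\end{proof}

For an invariant set $E$, let $E^*=\{x:\dist(x,E)\le C|x|\ell/N\}$. An upper bound for $K_w$ on $E$ holds on $E^*$ up to a factor $2$.

\begin{lem}\label{round}
Let $v,w$ be $\ell$-regular, and let $K_v\le K$ on an invariant set $E$. Let $K',\tau,\theta$ be as in \eqref{theta}, and let $1\le M\le\La$ with $M\theta\le c$. There are refinements $v',w'$ and invariant sets $F\subset E'$, with $E\subset E'\subset E^*$, such that:

(a) $D^2v'=D^2v$ outside $E'$, and $K_{v'}\le K'$ in $E'$. In $E'\setminus F$ we have $K_{v'}=1$ and $t_{v'}\ge e^\tau t_v/4$.

(b) $K_{w'}\le(1+\kappa)(1+\sigma)K_w$, where $0\le\sigma(x)\le CM\theta\le1$ and $\sigma=0$ outside $E^*$.

(c) $K_{w'}\le2K_w/M+10$ in $F$, and $\sigma=0$ where $K_w\le2$.

\noindent If $K_w\le M$ in $E$, we may replace (c) by

(c$'$) $\Delta w'\le-N^{-C}t_{w'}$ in $F$.
\end{lem}

\begin{proof}
Divide $\Omega$ into closed dyadic cubes of side comparable to $\ell/N$. We extend this grid, and everything built on it, by dilations. Let $E'$ be the union of the cubes $Q$ which meet $E$.

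For such a cube choose $x_Q\in Q\cap E$, and put $\bar H=D^2v(x_Q)+\frac12t_v(x_Q)I$. Then $D^2v\le\bar H$ in $Q$ and $K(\bar H)\le2K+n$. Apply Lemma \ref{lam} to $\bar H/t(\bar H)$ and extend $\phi$ periodically. For a dyadic $\eps\sim N^{-C'}\ell$, set
$$v'=v+\eps^2t(\bar H)\phi(x/\eps)\quad\mbox{in }Q.$$
Let $F$ be the part of $E'$ outside the copies of the finished cubes. Then $v'$ is a refinement and (a) holds.

There is a periodic $N^C$-Lipschitz function $0\le g_Q\le1$ with $\langle g_Q\rangle\le C\theta$ and $g_Q(x/\eps)=1$ on $F\cap Q$. Let $\eta_Q$ be a cutoff equal to $1$ in $Q$ and supported in the concentric double of $Q$.

For (c), let $f_0=1/M$ and $\gamma=0$, and sum below only over those $Q\subset E'$ in which $K_w\ge3$ somewhere. For (c$'$), let $f_0=0$ and $\gamma=1/(6M)$, and sum over all $Q\subset E'$. Define
\begin{gather*}
g=\min\Big\{1,\sum\eta_Q(x)g_Q(y)\Big\},\qquad\sigma=C_6M\theta\sum\eta_Q(x),\\
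f=(1+\sigma)(1-g)+f_0g,\qquad A(x,y)=I+fP_w(x).
\end{gather*}
By convexity, if $C_6$ is large,
$$\Big\langle\frac1{f+\gamma}\Big\rangle\le\frac1{1+\sigma+\gamma}+6M\langle g\rangle\le\frac1{1+\gamma}.$$
Where $\sigma(x_0)>0$ we have $A_1:=I-\gamma P_w(x_0)\ge I/2$. There we apply Lemma \ref{harm} with $f+\gamma$ in place of $f$ and with $\bar f=1+\gamma$. Elsewhere we take $\chi=0$. By \eqref{P} and Schauder estimates, Lemma \ref{hom} applies with $\delta=\kappa/24$.

By \eqref{AK}, the resulting $w'$ satisfies $K_{w'}\le\max\{1,(1+\kappa)fK_w\}$. We have $f\le1+\sigma$ everywhere, and $f=f_0$ on $F\cap Q$ for each $Q$ in the sum. This gives (b) and (c). In the case (c$'$) we have $A_\eps=I$ on $F$, so $\Delta w'\le-\delta t_w\le-N^{-C}t_{w'}$ there.
\end{proof}

\subsection{A gain at every point}
Here we use a majority argument. If a circle is covered by two arcs, then two of any three of its points lie in the same arc.

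\begin{lem}\label{amp}
Let $k\ge C$ be an integer, $0<\varrho\le1/2$, $p\ge2$ and $S=(k/\varrho)^C$. There are a function $0\le\Psi\in C^3(\R^3)$ and a matrix field $A^*$, both $p\Z^3$-periodic, such that:

(a) $\Psi\ge e^k$ where two coordinates are within $1-\varrho$ of $p\Z$, and $\Psi=0$ unless two coordinates are within $1$ of $p\Z$.

(b) $\Psi\le e^S$, and $|D^j\Psi|\le S(1+\Psi)$ for $j\le3$.

(c) $A^*$ is $S$-Lipschitz and equivariant under permutations and sign changes of the coordinates. Moreover $\tr A^*=3$, $A^*\ge I/S$ and $A^*:D^2\Psi\le S-\Psi/4$.
\end{lem}

\begin{proof}
Let $a$ be the $p$-periodic extension of $(1-s^2)_+^k$. Put $a_i=a(y_i)$, $\lambda=(2/\varrho)^{2k}$ and
$$\Psi=\lambda(a_1a_2+a_1a_3+a_2a_3)+\lambda^3a_1a_2a_3 .$$
Then (a) is clear. Distinguishing whether $1-s^2\ge(\varrho/2)^6$ or not, we find $|a^{(j)}|\le Ck^3\varrho^{-18}(a+\lambda^{-3})$ for $j\le3$. So each term $T$ of $\Psi$ satisfies $|D^jT|\le S_0(1+T)$ with $S_0=(k/\varrho)^C$. Hence the derivative bound in (b) holds with $S_1=4S_0$. Also $\Psi\le4\lambda^3$.

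We claim that $\lambda_{min}(D^2\Psi)\le S_1-\Psi$. We may assume $a_1\ge a_2\ge a_3$ and $\Psi>0$. Let $G=\lambda a_1a_2(1+\lambda^2a_3)$. Each of the two remaining terms is at most $G$, and also at most $\sqrt{G/\lambda}$. Choose a unit vector $e$ in the $(y_1,y_2)$ plane with $\p_e(a_1a_2)=0$ at the given point. Since $(\log a)''\le-2k$ and $\sqrt\lambda\ge2S_0$,
$$\Psi_{ee}\le-2kG+2S_0+\sqrt G\le S_1-3G\le S_1-\Psi .$$

Now use a periodic partition of unity at scale $c/S_1$, and average over the symmetries. We obtain an equivariant $CS_1$-Lipschitz field $\Pi\ge0$ with $\tr\Pi=1$ and $\Pi:D^2\Psi\le2S_1-\Psi/2$. Then $A^*=3(I+8S_1\Pi)/(3+8S_1)$ satisfies (c).
\end{proof}

Let $\Omega^\pm$ be the two closed shells into which $\{|x|_\infty=3/2\}$ divides $\Omega$.

\begin{lem}\label{all}
Let $w_0,w_1$ be $\ell$-regular. Let $F$ be a subset of $\Omega^+$ or of $\Omega^-$ on which $K_0\le\La^{12\beta}$ and $\Delta w_1\le-N^{-C}t_1$. There are refinements $w_0',w_1'$ such that:

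(a) At each point of $F$ we have $t_i'\ge N^{-C}\exp(\La^\beta)\,t_i$ for some $i$.

(b) At each point of $\Omega$, either $K_i'\le(1+\kappa)K_i$ for both $i$, or $K_i'\le\sqrt\La$ for both $i$.
\end{lem}

\begin{proof}
Let $k=\lceil\La^\beta\rceil$ and $\varrho=\La^{-C_7\beta}$, with $C_7$ chosen below. Let $\Psi_1,A_1^*$ be given by Lemma \ref{amp} with parameters $\varrho$ and $p=2$. Let $\Psi_0,A_0^*$ be given by the parameters $1/2$ and $p=1/\varrho$, evaluated at $(y-(1,1,1))/(2\varrho)$. We regard these as functions on $\R^n$, and complete each $A_i^*$ by an identity block.

Each $y_j$ is within $1-\varrho$ of $2\Z$ or within $\varrho$ of $1+2\Z$. Therefore
\begin{equation}\label{maj}
\max\{\Psi_0,\Psi_1\}\ge e^k\quad\mbox{everywhere.}
\end{equation}
Let $\xi(y)$ be a periodic cutoff, equal to $1$ on the support of $\Psi_0$ and supported in a set of density $C\varrho^2$.

The hypotheses hold, up to a factor $2$, in a neighborhood $U$ of $F$ of width $N^{-C}\ell$. The dyadic dilates of $U$ are disjoint, and we repeat in them whatever is done in $U$. Choose cutoffs $\zeta_1,\zeta_2,\zeta_3$ at this scale, supported in $U$, with $\zeta_3=1$ on $F$ and $\zeta_j=1$ on the support of $\zeta_{j+1}$. Set
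\begin{align*}
A_1(x,y)&=I+(1-\zeta_1)P_{w_1}+\zeta_2\,(A_1^*(y)-I),\\
A_0(x,y)&=(1-\zeta_2\xi(y))\,(I+(1+\zeta_1)P_{w_0})+\zeta_2\xi(y)A_0^*(y).
\end{align*}
We check hypothesis (2) of Lemma \ref{hom}. If $\zeta_2(x_0)=0$, take $\chi=0$. Otherwise $\zeta_1(x_0)=1$, and we write $A=A_i(x_0,\cdot)$ and $H=D^2w_i(x_0)$.

Let $i=1$. Then $A-I$ is a traceless $3\times3$ block. So $(A-I):H$ is a linear combination of the functions $h=A_{jl}$ and $h=A_{jj}-A_{ll}$, with $j<l\le3$. Each $h$ is odd under a reflection for which $A$ is equivariant. There is a unique constant $\bar h$ such that $A:D^2\chi=\bar h-h$ has a periodic solution. By symmetry $\bar h=0$, and $\chi$ can be taken odd. Then $\chi$ vanishes on parallel hyperplanes at distance at most $2$ from each other. The maximum principle in the slabs between them gives $|\chi|\le N^C$. Summing, we obtain a corrector with $A:(H+D^2\chi)=\tr H\le-N^{-C}t_1(x_0)$.

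Let $i=0$. Then $A$ equals $\bar A=I+2P_{w_0}(x_0)$ outside a set of density $C\varrho^2$. Its eigenvalues lie between $\La^{-C\beta}$ and $\La^{C\beta}$, with $C$ independent of $C_7$. Let $\chi$ be the periodic solution of
$$A:D^2\chi-\chi=(\bar A-A):H .$$
Let $b=\max|\chi|=\pm\chi(y_0)$ and $R^2=2\max\tr A$. Apply the ABP estimate to $\pm\chi-\frac b2(1+|y-y_0|^2/R^2)$ in its positivity set. It gives $b\le\La^{C\beta}\varrho^{2/n}t_0(x_0)$, which is at most $t_0(x_0)/4$ for $C_7$ large. By \eqref{P},
$$A:(H+D^2\chi)=\bar A:H+\chi\le-t_0(x_0)/4 .$$

In both cases Schauder estimates give the required $C^2$ bound. We now fix $\beta$ so small that all the powers $\La^{C\beta}$ in this proof are below $\La^{1/4}$. Lemma \ref{hom} gives refinements $\tilde w_i$ with $A_i(x,x/\eps):D^2\tilde w_i\le-\delta t_i$, where $\delta=N^{-C}$. Let $\tilde t_i$ be a mollification of $t_i$ at scale $\ell/N$. Put
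$$w_i'=\tilde w_i+\eps^2b_i(x)\Psi_i(x/\eps),\qquad b_i=\delta\La^{-2}\,\tilde t_i\,\zeta_3^{\lceil\La\rceil}.$$
We have $\Psi_i\le e^{\La/2}$. Distinguishing whether $\zeta_3\ge1/e$ or not, we get
$$|D^jb_i|(1+\Psi_i)\le(N^C/\ell)^j(\delta t_i+b_i\Psi_i),\qquad 1\le j\le3,$$
with $C$ independent of $\eps$. Also $A_i:D^2\Psi_i\le\La-\Psi_i/4$ on the support of $b_i$. So, if $C'$ is large,
$$A_i(x,x/\eps):D^2w_i'\le-\tfrac18(\delta t_i+b_i\Psi_i).$$
By \eqref{AK}, $t_i'\ge\La^{-3}(\delta t_i+b_i\Psi_i)$. This weight is constant up to a factor $2$ on balls of radius $\eps N^{-C}$. The added term, and $\eps$ times its third derivatives, are bounded by $N^C$ times the weight. Thus $w_i'$ is a refinement, and (a) follows from \eqref{maj}.

Finally, $A_i=I+P_{w_i}$ outside the dilates of $U$, while in $U$ both $A_i$ have ellipticity ratio at most $\La^{C\beta}$. So (b) follows from \eqref{AK}.
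\end{proof}

\subsection{The iteration}
A \emph{step} is one application of Lemma \ref{round} or Lemma \ref{all}. There will be fewer than $\La^n$ steps. After $j$ steps we put $\omega=(1+\kappa)^j\le2$. Given numbers $B_0,B_1$, a point is of

\emph{class I} if $K_0\le\omega B_0$, $K_1\le\omega B_1$ and $\min\{K_0,K_1\}\le\omega$;

\emph{class II} if $\max\{K_0,K_1\}\le\omega\sqrt\La$.

\noindent Thus the factor $1+\kappa$ lost in a step does not change the class. The pair is \emph{$(B_0,B_1)$-admissible} if every point is of class I or II.

Fix $\tau_0,\tau_1\in[\log^4\La,\La^\beta]$. A point \emph{gains} in a step if, for some $i$, the value of $t_i$ there is multiplied by at least $N^{-C}e^{\tau_i}$.

\begin{lem}\label{gen}
Let a regular pair be $(B_0,B_1)$-admissible, with $\La^{1-\beta}\le B_i\le\frac32\La$, and choose one of the shells $\Omega^\pm$. In $C\log\La$ steps we can make every point of this shell gain, and end with a $(B_0',B_1')$-admissible pair, where
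$$B_0'=B_0(1+C\tau_1B_1^{1-n}),\qquad B_1'=B_1(1+C\tau_0B_0^{1-n}).$$
\end{lem}

\begin{proof}
Call a point \emph{settled} if it has gained during these steps and is currently of class I for $(B_0',B_1')$. Let $J=J(n)$ be large and $b_0=1/(10J)$.

\emph{1. The first two steps.} Apply Lemma \ref{round} with
\begin{gather*}
v=w_1,\quad w=w_0,\quad E=\{K_1\le\omega\},\\
K=2,\quad K'=b_0B_1/4,\quad\tau=\tau_1,\quad M=20/b_0 .
\end{gather*}
Here $\theta\le C\tau_1B_1^{1-n}$, so the points of $E'\setminus F$ become settled. On $F$ we have $K_i\le b_0B_i/4$ for both $i$. The same holds at the former class II points outside $E'$. At all other points $K_0\le\omega$, by (b) and (c).

Repeat with the indices exchanged. Now every unsettled point satisfies
\begin{equation}\label{b}
K_0\le bB_0,\qquad K_1\le bB_1
\end{equation}
with $b=b_0$.

\emph{2. Descent.} Suppose \eqref{b} holds on the set $E$ of unsettled points, with $\La^{5\beta-1}\le b\le b_0$. Apply Lemma \ref{round} with
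$$v=w_1,\quad K=bB_1,\quad K'=JK,\quad\tau=\La^\beta,\quad M=J^{3/2}.$$
Since $n\ge3$, we have $\theta\le2J^{-2}$, so $M\theta\le c$ for $J$ large. In $E^*$ the new $K_0$ is at most $5bB_0\le B_0$. By (a)--(c), all points outside $F$ are now settled. On $F$ we have $K_1\le JbB_1$ and $K_0\le3J^{-3/2}bB_0$.

Apply the lemma again, with $E=F$, $v=w_0$, $K=3J^{-3/2}bB_0$, $K'=JK$ and the same $\tau,M$. In $E^*$ the new $K_1$ is at most $5JbB_1\le B_1$. So the points outside the new set $F$ are settled. On it, \eqref{b} holds with $3J^{-1/2}b\le b/2$ in place of $b$.

After $C\log\La$ repetitions, $K_0,K_1\le\La^{6\beta}$ on the set $E$ of unsettled points.

\emph{3. The last two steps.} Apply Lemma \ref{round}, in the version (c$'$), with
$$v=w_0,\quad K=M=\La^{6\beta},\quad K'=\La^{12\beta},\quad\tau=\La^\beta.$$
The points of $E^*$ are now of class II, and the others remain of class I. Every point outside $F$ has gained. Finally apply Lemma \ref{all} to the part of $F$ in the chosen shell. By its part (b), the pair remains admissible.
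\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
Start from $w_0=w_1=-\log|x|$. This function is $c$-regular and has $K=1$. Apply Lemma \ref{gen} $2q$ times, alternating between $\Omega^+$ and $\Omega^-$.

For (i), take $\tau_0=\tau_1=\log^4\La$ and $q=\lfloor c\La^{n-1}/\tau_0\rfloor$, and start with $B_0=B_1=\La$. For $c$ small, both $B_i$ stay below $\frac32\La$.

For (ii), take $\tau_0=\La^\beta$, $\tau_1=\log^4\La$ and $q=\lfloor c\La^{n-1}\log\La/\tau_0\rfloor$. Start with $B_0=\La$ and $B_1=\La^{1-\beta/n}$. In total $B_1$ is multiplied by at most $\La^{Cc}\le\La^{\beta/n}$. The number $B_0$ is multiplied by at most $\exp(C\La^{-\beta/n}\log^5\La)\le\frac32$.

In both cases consider
$$h=\frac{\log t_0}{\tau_0}+\frac{\log t_1}{\tau_1}.$$
A step lowers $h$ by at most $C/\log^2\La$. At a point which gains, it raises $h$ by at least $1-C/\log^2\La$. So two consecutive applications of Lemma \ref{gen} raise $h$ by at least $1/2$ everywhere in $\Omega$. At the end, each point satisfies $\log t_i\ge L_i:=q\tau_i/5$ for some $i$. Finally, $\ell\ge\exp(-Cq\log^3\La)\ge e^{-L_1/100}$.
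\end{proof}

\section{Applications}

\subsection{The Krylov--Safonov constants}
We pass from the pair to a solution through the double obstacle problem. Let $W^-\le W^+$ belong to $H^1(B_1)\cap C(\overline B_1)$. Minimize the Dirichlet integral among the functions between them with boundary values $W^-$. The minimizer $u$ is continuous, superharmonic in $\{u<W^+\}$ and subharmonic in $\{u>W^-\}$.

A test function touching $u$ from below either has nonpositive Laplacian or also touches $W^+$. The symmetric statement holds from above. So $u$ satisfies the two inequalities defining $S(C\La)$ wherever $W^+$ and $-W^-$ are supersolutions of $\mathcal M^-_{C\La}$.

\begin{proof}[Proof of Theorem \ref{sharp}]
It suffices to find the examples in $S(C\La)$. Let $w_i=\psi_i-\log|x|$ be given by Proposition \ref{pair}, and let $m_i=\min\psi_i$. At a minimum point in $\Omega$ we have $t_i\le1$, so $|m_i|\le1/\ell$.

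If $t_i(x)\ge e^{L_i}$, then the second derivative of $\psi_i$ is at most $-t_i(x)/4$ along a segment of length $\ell/2$ centered at $x$. Hence $\psi_i(x)-m_i\ge c\ell^2e^{L_i}$. So at every point
\begin{equation}\label{big}
\psi_0-m_0\ge e^{3L_0/4}\quad\mbox{or}\quad\psi_1-m_1\ge e^{3L_1/4}.
\end{equation}

\emph{The upper bound for $\alpha$.} Use case (i), and put
$$\alpha=e^{-L_0/2},\qquad W_i=|x|^\alpha(\alpha\psi_i-1).$$
By \eqref{big}, $W_0+W_1\ge0$. By interpolation, $|\nabla\psi_i|\le C\La\ell^{-2}t_i$ in $\Omega$. Therefore, in $\Omega$,
$$\big|\alpha^{-1}|x|^{-\alpha}D^2W_i-D^2w_i\big|\le C\alpha(1+|\psi_i|+|\nabla\psi_i|)\le t_i/2 .$$
By scaling, $K(D^2W_i)\le C\La$ away from the origin.

Let $u$ solve the obstacle problem with $W^+=W_0$ and $W^-=-W_1$. Then $u\le-|x|^\alpha/2$ at the minimum points of $\psi_0$, and $u\ge|x|^\alpha/2$ at those of $\psi_1$. Such points exist in every annulus $B_s\setminus B_{s/2}$. So no test function touches $u$ at $0$, and $u\in S(C\La)$. Moreover
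\begin{equation}\label{osc}
\osc_{B_s}u\ge s^\alpha/2\qquad\mbox{for all }s<1 .
\end{equation}

\emph{The lower bound for $H$.} Use case (ii). With $T=e^{L_0/2}$, take
$$W^+=\min\{1+w_0-m_0,\ 3T\},\qquad W^-=\max\{T(3-w_1+m_1),\ 1\}.$$
Both are constant near $0$ and take values in $[1,3T]$. Where $W^->1$ we have $\psi_1-m_1<3$, so $W^+=3T$ by \eqref{big}. Thus $W^-\le W^+$, and the solution $u\ge1$ belongs to $S(C\La)$. The minimum points of $\psi_0$ and $\psi_1$ in $B_{1/2}\setminus B_{1/4}$ give $\inf_{B_{1/2}}u\le3$ and $\sup_{B_{1/2}}u\ge T$.

\emph{The opposite bounds.} We have $S(\La)\subset\mathcal P^I_{n\La}(r)$ for all $r$ and all $I\subset(0,\infty)$. A nonnegative uniformly continuous function lies in $\mathcal W^a_{2,0}(\rho)$ for small $\rho$. So the lower bound for $\alpha$ follows by iterating Theorem \ref{main}.

Now let $0<u\in S(\La)$ with $\inf_{B_{1/2}}u<1$. Theorem \ref{WH} with $r\to0$, used along a chain of balls, gives $|\{u>T\}\cap B_{3/4}|\le CT^{-\eps}$ with $\eps=c\La^{1-n}$. Suppose that $u(x_0)=T$ and $u\le2T$ in $B_s(x_0)\subset B_{3/4}$. The ABP estimate for $u-T/2-2T|x-x_0|^2/s^2$ gives
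$$s\le C\La\,|\{u>T/2\}\cap B_{3/4}|^{1/n}\le C\La T^{-\eps/n}.$$
If $T\ge\La^{C'/\eps}$ with $C'$ large, then the radii $2C\La(2^jT)^{-\eps/n}$, $j\ge0$, have sum less than $1/8$. If $u$ reached this level in $B_{1/2}$, we would find points $x_j\in B_{5/8}$ with $u(x_j)\ge2^jT$ for all $j$. This is impossible, so $H\le\La^{C'/\eps}$.
\end{proof}

\subsection{Optimality of the two-scale estimates}\label{opt}
\

\emph{The size of $\eta$.} By \eqref{osc} there is $s$ with $\osc_{B_{s/2}}u\ge4^{-\alpha}\osc_{B_s}u$. Rescale $B_s$ to $B_1$ and normalize the range of $u$ to $[0,1]$. Then $u$ and $1-u$ lie in $\mathcal P^I_{C\La}(r)\cap\mathcal W^a_{2,0}(\rho)$ for every $r$, every $I\subset(0,\infty)$ and all small $\rho$. Hence in Theorem \ref{main} we must have $\eta\le\exp(-c\La^{n-1})$ for large $\La$, even when $M=2$ and $\delta=0$.

\emph{The density.} Let $u$ be $\eps\Z^n$-periodic with $\eps\ll r$. For each $\xi$ there is a period $z\in B_r$ with $\La(z\cdot\xi)^2>|z|^2$. The second difference along $z$ shows that $u,1-u\in\mathcal P^I_\La(r)$ for all $I\subset(0,\infty)$. We can take $u$ equal to $0$ and to $1$ on sets of density close to $1/2$. So Theorem \ref{main} fails for every $\delta>1/2$.

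\emph{The radius.} Let $R=(\La-1)r/4$ and let $u$ be a large multiple of $(R^2-\dist(x,8R\Z^n)^2)^+$. Since $u$ is locally concave away from the spheres, $aP_\La$ can touch it only on a sphere. Choose coordinates so that this happens at $0\in\p B_R(Re_n)$. Then $b=se_n$ with $s\ge0$. The inequality $P_\La\le0$ on the sphere gives $s\le R$. The same inequality on the ray in the direction $\pm\xi$ which misses the ball gives $s\ge(\La-1)r/2$. This is a contradiction, so $u\in\mathcal P_\La^{[1,T]}(r)$ for all $T$. Therefore Theorem \ref{WH} fails with $\rho=R/4$.

\emph{The exponents.} Apply Lemma \ref{lam} with $H=-I$, $K'=\La-1$ and $\tau=\log^4\La$. Repeat it, rescaled, in each finished cube. After $j$ stages we have a smooth supersolution $w=\phi_j-|x|^2/2$ of $\mathcal M^-_\La$, with $\phi_j\in C_c^\infty((0,1)^n)$. It satisfies $D^2w\le-e^{j\tau}I$ on cubes with sides at least $N^{-Cj}$ and total measure at least $\exp(-Cj\tau\La^{1-n})$.

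By the minimum principle $w\ge-C$ in the unit cube. Hence $w+C\ge e^{j\tau/2}$ on the middle halves of the finished cubes. Letting $j\to\infty$, we see that the weak Harnack exponent is at most $C\La^{1-n}$, whatever the constant in front.

Finally, extend $\phi_j$ periodically and replace it by $\eps^2\phi_j(x/\eps)$ with $\eps$ small. This gives uniformly bounded supersolutions with the same distribution of Hessians. So the exponent in the $W^{2,\eps}$ estimate for supersolutions is also at most $C\La^{1-n}$, which proves the conjecture of \cite{M}.

\end{document}
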